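\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Non-positive curvature which cannot be improved}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed Riemannian manifolds of non-positive sectional curvature which have Gromov hyperbolic fundamental groups, but carry no Riemannian metric of negative sectional curvature.
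\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Locally, the value of an upper curvature bound is immaterial. By a theorem of Lytchak and Stadler \cite{LS}, a small ball in a CAT($\kappa$) space becomes CAT($-1$) after a conformal change. They ask whether the bound $0$ can also be improved to $-1$ globally, on a given CAT(0) space.

The classical form of this problem concerns closed Riemannian manifolds. Here a flat plane in the universal cover prevents any improvement. The closed non-positively curved manifolds without such planes are the closed visibility manifolds of Eberlein and O'Neill, \cite{Eb}, \cite{EO}. Equivalently, they are the ones with Gromov hyperbolic fundamental group. It is a folklore question whether all of them admit metrics of negative curvature. We show that the answer is negative.

\begin{thm}\label{thm:main}
In every sufficiently large dimension there is a closed Riemannian manifold $M$ of non-positive sectional curvature such that $\pi_1(M)$ is Gromov hyperbolic and $M$ admits no Riemannian metric of negative sectional curvature.

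More precisely, let $N$ be a complete non-positively curved Riemannian manifold, of any dimension, such that a finite index subgroup of $\pi_1(M)$ embeds into $\pi_1(N)$. Then:
\begin{enumerate}
\item If $N$ is closed, its universal cover contains a flat triangle.
\item The curvature of $N$ is not pinched between two negative constants.
\end{enumerate}
\end{thm}

A \emph{flat triangle} is a convex subset isometric to a non-degenerate solid Euclidean triangle. Thus the topology of $M$ excludes flat planes and, at the same time, enforces flat triangles. For analytic metrics these two properties are incompatible:

\begin{cor}\label{cor:analytic}
No finite cover of $M$ admits a real analytic Riemannian metric of non-positive sectional curvature.
\end{cor}

\begin{rem}
The lower curvature bound in (2) is needed, since $dt^2+e^{2t}g_M$ is a complete metric of curvature $\leq -1$ on $\R\times M$.
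\end{rem}

The closest earlier result is due to Brady and Crisp \cite{BC}. They found a hyperbolic group of CAT(0) dimension $2$ and CAT($-1$) dimension $3$. So their obstruction lives on $2$-complexes and disappears when the dimension is increased. The manifolds in \cite{DJ}, \cite{CD}, \cite{DJL} separate singular from Riemannian curvature bounds, and the recent example \cite{OAI} separates hyperbolic groups from CAT(0) groups. Spaces of non-positively curved metrics on manifolds with hyperbolic fundamental group are studied in \cite{FO}.

Our obstruction uses that tangent spaces are linear. It is carried by a subgroup of $\pi_1(M)$ which does act geometrically on a singular CAT($-1$) space. Hence we leave open the following well-known problem.

\begin{question}
Does every hyperbolic CAT(0) group act geometrically on a CAT($-1$) space?
\end{question}

\subsection{Auxiliary results of independent interest}
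The subgroup just mentioned is the fundamental group of a finite complex of Euclidean triangles which is \emph{modelled on} a symmetric space $S$ of non-compact type. Informally, each vertex star is embedded in $S$ as a union of flat triangles, and these embeddings are compatible; see Definition \ref{defn:model}.

\begin{thm}\label{thm:complex}
There is a triangle complex $F$, modelled on a symmetric space of rank two, such that $\pi_1(F)$ is a non-elementary hyperbolic group with the following property.

Let $N$ be a complete non-positively curved Riemannian manifold, and let a finite index subgroup $G'$ of $\pi_1(F)$ be embedded in $\pi_1(N)$. If $N$ is closed, or if $G'$ fixes no point at infinity of the universal cover $\tilde N$, then $\tilde N$ contains a flat triangle.
\end{thm}

The main task is to put such a complex into a closed manifold without creating flat planes. In rank two this is always possible.

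\begin{thm}\label{thm:thick}
Let $F$ be a triangle complex modelled on a symmetric space $S$ of rank two, and assume that $\pi_1(F)$ is hyperbolic. Then, in every dimension $\geq \dim S+3$, there is a closed non-positively curved Riemannian manifold $M$ such that $\pi_1(M)$ is hyperbolic and contains $\pi_1(F)$.
\end{thm}

We first thicken $F$ to a compact locally symmetric manifold $W$ with boundary. We do not try to make $\partial W$ convex. Instead, we verify a much weaker inequality, which suffices to produce convexity by a conformal change. Our sign convention is that the second fundamental form $\II$ of the boundary of a convex domain is non-negative.

\begin{thm}\label{thm:conf}
Let $W$ be a compact domain with smooth non-empty boundary in a Riemannian manifold with $\sec\leq0$. Assume that
\begin{equation}\label{eq:cond}
\tr_\sigma \II+2\sqrt{-\sec(\sigma)}>0
\end{equation}
for all $2$-planes $\sigma$ tangent to $\partial W$. Let $X$ be obtained from $W$ by attaching an open collar. Then a constant multiple of the metric of $W$ extends to an asymptotically hyperbolic metric on $X$ with $\sec<0$ on $X\setminus W$.
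\end{thm}

\subsection{Comments}
Theorem \ref{thm:complex} is an equality case of Garland's method \cite{Gar}, \cite{Zuk}, in its non-linear form due to Wang \cite{Wang} and Izeki--Nayatani \cite{IN}; compare also the angle criterion in \cite{Kas}. With a larger spectral gap in the links, this method would give a fixed point. We need links of large girth whose gap is exactly the critical one, and which embed in the right way into a symmetric space. They are obtained by choosing random generators of a finite group, as in the theorem of Alon and Roichman \cite{AR}.

The idea of improving curvature by a conformal factor with a logarithmic pole, used for Theorem \ref{thm:conf}, is taken from \cite{LS}. Intrinsic upper curvature bounds of non-convex domains are characterized in \cite{ABB}. The role of rank two in Theorem \ref{thm:thick} is similar to that of dimension two in \cite{LS2}.

The passage from open to closed manifolds rests on Ontaneda's Riemannian hyperbolization. It is used only in Proposition \ref{prop:close}. We make no attempt to estimate the dimension of our examples.

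\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes definitions and states the results we quote. Section \ref{sec:conf} contains the proof of Theorem \ref{thm:conf} and the closing of ends. Theorem \ref{thm:thick} is proved in Section \ref{sec:thick}. The complex $F$ is built in Section \ref{sec:complex}, and the remaining statements are derived in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Non-positive curvature}
Our general reference is \cite{BH}. Riemannian metrics are smooth, and $B_r(x)$ denotes an open ball. By a \emph{flat} in a Riemannian manifold we mean a totally geodesic isometric immersion of $\R^2$. A compact non-positively curved manifold with convex, possibly empty, boundary has hyperbolic fundamental group if and only if it contains no flat, \cite[III.H.1.5]{BH}.

Any three points of a Hadamard manifold satisfy
\begin{equation}\label{eq:cos}
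2\langle \log_x y,\log_x z\rangle\geq d^2(x,y)+d^2(x,z)-d^2(y,z).
\end{equation}
If equality holds, then the points lie on a geodesic or span a flat triangle, \cite[II.2.9]{BH}.

\subsection{Symmetric spaces and triangle complexes}
Let $S$ be a symmetric space of non-compact type, \cite{Hel}. We fix $o\in S$ and let $K$ be its stabilizer in the isometry group. For tangent vectors $v,w$ at the same point, put
$$q(v,w)=-\langle R(v,w)w,v\rangle.$$
This is a non-negative quadratic form in either variable. A linear subspace is \emph{abelian} if $q$ vanishes on it, and the rank of $S$ is the largest dimension of an abelian subspace. Vectors which satisfy $q=0$ pairwise commute in the Lie algebra and span an abelian subspace. For $\xi\in T_oS$, let $\mathsf T(\xi)$ be the transvection taking $o$ to $\exp_o\xi$. On an abelian subspace, $\mathsf T$ is a homomorphism and $\exp_o$ is an isometric embedding.

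Let $\sec\geq-\kappa$ on $S$, and let $d_y$ be the distance function of a point $y$. Away from $y$ we have
\begin{equation}\label{eq:hess}
\Hess d_y(v,v)\geq \kappa^{-1/2}\, q(\nabla d_y,v).
\end{equation}
Indeed, both forms vanish on $\nabla d_y$. In the orthogonal complement, $\Hess d_y$ acts on the $\lambda^2$-eigenspace of $q(\nabla d_y,\cdot)$ as multiplication by $\lambda\coth(\lambda d_y)\geq\lambda\geq\kappa^{-1/2}\lambda^2$, or by $1/d_y$ if $\lambda=0$.

A \emph{triangle complex} is a finite connected simplicial complex which is the union of its $2$-simplices, each of them being a Euclidean triangle, with matching edge lengths. It carries the induced length metric. For a triangle $\Delta$, let $E_\Delta$ be the Euclidean vector plane spanned by the differences of its points.

\begin{defn}\label{defn:model}
A triangle complex is \emph{modelled on $S$} if we are given
\begin{itemize}
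\item for each vertex $v$ of each triangle $\Delta$, a linear isometry $I_{\Delta,v}$ from $E_\Delta$ onto an abelian plane in $T_oS$, and
\item for each oriented edge $vv'$, an element $k_{vv'}=k_{v'v}^{-1}\in K$,
\end{itemize}
subject to the following conditions.
\begin{enumerate}
\item[(a)] If $v,v',v''$ are the vertices of $\Delta$, in any order, then $k_{vv'}k_{v'v''}=k_{vv''}$ and $k_{vv'}\circ I_{\Delta,v'}=I_{\Delta,v}$.
\item[(b)] For each vertex $v$, the maps $z\mapsto I_{\Delta,v}(z-v)$ fit together to an injective map $L_v$ from the closed star of $v$ to $T_oS$.
\end{enumerate}
\end{defn}

\subsection{Ends and Riemannian hyperbolization}
For a Riemannian metric $g$ and a smooth function $u$, the curvature $\sec'$ of $e^{2u}g$ is given by
\begin{equation}\label{eq:conf}
e^{2u}\sec'(\sigma)=\sec(\sigma)-\tr_\sigma\Hess u+|\nabla^\sigma u|^2-|\nabla u|^2.
\end{equation}
Here $\nabla^\sigma u$ is the orthogonal projection of the gradient to $\sigma$.

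A connected Riemannian manifold $X$ is \emph{asymptotically hyperbolic} if it is the interior of a compact manifold $\bar X$ with non-empty boundary and its metric has the form $x^{-2}\bar g$. Here $\bar g$ is a smooth metric on $\bar X$, and $x\geq 0$ is a smooth function which vanishes exactly on $\partial\bar X$ and satisfies $|dx|_{\bar g}=1$ there. Such a manifold is complete. By \eqref{eq:conf}, its curvature equals
\begin{equation}\label{eq:ah}
x^2\sec_{\bar g}(\sigma)+x\tr_\sigma\Hess_{\bar g}x-|dx|^2_{\bar g},
\end{equation}
and this tends to $-1$ at infinity.

\begin{thm}[Ontaneda]\label{thm:ont}
Let $(B,h)$ be a closed connected Riemannian manifold which bounds a compact smooth manifold, and assume that the Whitehead group of $\pi_1(B)$ vanishes. Then there are arbitrarily large numbers $s$ for which there exists a compact Riemannian manifold $Z$ with $\sec<0$, such that a collar of $\partial Z=\{s\}\times B$ is isometric to
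$$\big([s,s+1)\times B,\; dt^2+e^{2t}h\big).$$
\end{thm}

This statement is not displayed as a separate theorem in \cite{Ont}. It is what Section 11 there establishes, on the basis of 8.5.1, in order to deduce Theorem A on cusps; see also \cite{Ont2}. In that deduction, the almost flatness of $B$ serves only to make the Whitehead group vanish and to provide a cusp which is then glued to $Z$. The construction is used for general $B$ in \cite[Theorem 1.1]{Bel}.

We will combine it with the fact that torsion-free hyperbolic groups have trivial Whitehead group, \cite{BLR}.

\section{Conformal changes near the boundary}\label{sec:conf}

\subsection{Creating a hyperbolic end}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
Let $g$ be the ambient metric, and let $t$ be the signed distance from $\partial W$, positive outside of $W$. It is smooth near $\partial W$. For a $2$-plane $\sigma$ based near $\partial W$, set
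$$a(\sigma)=|\nabla^\sigma t|^2\in[0,1],\qquad H(\sigma)=\tr_\sigma\Hess t+2\sqrt{-(1-a(\sigma))\sec(\sigma)}.$$
The function $H$ is continuous. By \eqref{eq:cond}, it is positive on the compact set of planes with $t=0$ and $a=0$. Hence, for sufficiently small $\epsilon>0$,
\begin{equation}\label{eq:H}
H+a/\epsilon>0\quad\text{on all planes over }\{0\leq t\leq\epsilon\}.
\end{equation}
Indeed, planes violating \eqref{eq:H} for $\epsilon\to0$ would subconverge to a plane with $t=0$, $a=0$ and $H\leq0$.

Choose a smooth non-decreasing function $\chi$ which vanishes exactly on $(-\infty,0]$ and equals $1$ on $[\epsilon/2,\infty)$. Define $u:(-\infty,\epsilon)\to\R$ by
$$u(0)=0,\qquad u'(t)=\frac{\chi(t)}{\epsilon-t}.$$
On $(0,\epsilon)$ we have $u'>0$ and $u''\geq u'/\epsilon$. Consider the metric $e^{2u(t)}g$ on $X=\{t<\epsilon\}$. It agrees with $g$ on $W$. Outside of $W$, formula \eqref{eq:conf} and the inequality between arithmetic and geometric means give
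\begin{align*}
-e^{2u}\sec'(\sigma)&=-\sec(\sigma)+(1-a)(u')^2+u'\tr_\sigma\Hess t+a\,u''\\
&\geq u'\cdot(H+a/\epsilon)>0.
\end{align*}
For $t\geq\epsilon/2$, the new metric is a constant multiple of $(\epsilon-t)^{-2}g$. So it is asymptotically hyperbolic after rescaling.
\end{proof}

\subsection{Closing the end}
The next lemma is standard.

\begin{lem}\label{lem:warp}
An asymptotically hyperbolic metric on $X$ can be changed in an arbitrarily small neighborhood of $\partial\bar X$, keeping the curvature negative there, so that the complement of some compact set becomes isometric to $\big((s_0,\infty)\times\partial\bar X,\,dt^2+e^{2t}h\big)$.
\end{lem}

\begin{proof}
Using the gradient lines of $x$, write a collar of $\partial \bar X$ as $[0,x_0)\times\partial\bar X$. There $\bar g=dx^2+h+x\beta$, with a metric $h$ on $\partial \bar X$ and a smooth tensor $\beta$. Let $\chi$ be a smooth function which is $0$ near $0$ and $1$ on $[1,\infty)$. Replace $\bar g$ by
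$$\bar g_\delta=dx^2+h+\chi(x/\delta)\,x\beta.$$
On $\{x\leq\delta\}$ the last summand is $O(\delta)$, its first derivatives are $O(1)$ and its second derivatives are $O(1/\delta)$. By \eqref{eq:ah}, the curvature of $x^{-2}\bar g_\delta$ on this set is $-1+O(\delta)$. It remains to put $t=-\log x$.
\end{proof}

\begin{prop}\label{prop:close}
Let $X$ be asymptotically hyperbolic, non-positively curved and without flats. For every $k\geq3$, the group $\pi_1(X)$ embeds into the fundamental group of a closed non-positively curved manifold of dimension $\dim X+k$ which has no flats.
\end{prop}

\begin{proof}
The set $X_0\subset X$ of base points of planes with zero curvature is compact. We apply Lemma \ref{lem:warp} away from $X_0$. This creates no flats, since any flat lies in $X_0$. Now the metric is $x^{-2}(dx^2+h)$ for $x<x_0$. In particular, $X$ deformation retracts to a compact domain with convex boundary. So $\pi_1(X)$ is torsion-free and hyperbolic.

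Let $\rho$ be the distance from a point in the hyperbolic space $H^k$, and consider the warped product
$$X'=\big(H^k\times X,\ g_{H^k}+\cosh^2\!\rho\cdot g_X\big).$$
Let a plane $\sigma$ have the orthonormal basis $\xi_1+\eta_1$, $\xi_2+\eta_2$, with $\xi_i$ tangent to $H^k$ and $\eta_i$ tangent to $X$. Since $\Hess\cosh\rho=\cosh\rho\cdot g_{H^k}$, the formula of Bishop and O'Neill \cite{BO} reads
\begin{align*}
\sec(\sigma)={}&-|\xi_1\wedge\xi_2|^2-|\xi_1\otimes\eta_2-\xi_2\otimes\eta_1|^2\\
&+\frac{\sec_X(\eta_1\wedge\eta_2)-\sinh^2\rho}{\cosh^2\rho}\,|\eta_1\wedge\eta_2|^2.
\end{align*}
Thus $X'$ is non-positively curved. All its planes of zero curvature are tangent to the totally geodesic submanifold $X=\{\rho=0\}$ and are based in $X_0$.

We claim that $X'$ is asymptotically hyperbolic. Realize $H^k$ as the hemisphere $\{y_0>0\}\subset S^k$ with the metric $y_0^{-2}g_{S^k}$. Then $\cosh\rho=1/y_0$, and the metric of $X'$ is $y_0^{-2}(g_{S^k}+g_X)$. This has the required form along $S^{k-1}\times X$. Over $\{x<x_0\}$ the metric equals
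$$(xy_0)^{-2}\,\big(x^2g_{S^k}+dx^2+h\big).$$
Here $x^2g_{S^k}+dx^2$ is the Euclidean metric of a half-ball in polar coordinates, and $xy_0$ is the height function of this half-ball. So we obtain the desired compactification by adding $S^{k-1}\times X$ and one copy of $\partial\bar X$, placed at the center of the half-ball.

The boundary $B$ of this compactification is homeomorphic to the union $(S^{k-1}\times\bar X)\cup(D^k\times\partial\bar X)$. As $k\geq3$, it is connected and $\pi_1(B)=\pi_1(X)$. Therefore, the Whitehead group of $\pi_1(B)$ vanishes.

Apply Lemma \ref{lem:warp} to $X'$, away from $X_0$, and let $h'$ be the resulting metric on $B$. Take $s>s_0$ and $Z$ from Theorem \ref{thm:ont}, applied to $(B,h')$. Cutting off the part $\{t>s\}$ of $X'$ and gluing in $Z$, we obtain a closed non-positively curved manifold $M$. A flat in $M$ would be a flat in $X$, so there is none. The remaining part of $X'$ is a deformation retract of $X'$ and is locally convex in $M$. Hence $\pi_1(X)\to\pi_1(M)$ is injective, \cite[II.4.14]{BH}.
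\end{proof}

\section{Thickening in rank two}\label{sec:thick}

In this section $F$ and $S$ are as in Theorem \ref{thm:thick}, and $G=\pi_1(F)$. Let $F_R$ be the universal cover of $F$, rescaled by a factor $R>0$. The data of Definition \ref{defn:model} lift to $F_R$.

\subsection{The developing map}

\begin{lem}\label{lem:dev}
For every $R$ there are an isometric action of $G$ on $S$ and an equivariant map $D:F_R\to S$ which embeds each triangle isometrically. Moreover, there is $C\geq1$, independent of $R$, such that for all $z\in F_R$ and $0<s\leq R/C$:
\begin{enumerate}
\item The area of $B_s(z)$ lies between $s^2/C$ and $Cs^2$. Non-trivial elements of $G$ move $z$ by at least $R/C$.
\item The triangles meeting $B_s(z)$ have a common point in $B_{Cs}(z)$.
\item We have $d(z,z')\leq C\cdot d(Dz,Dz')$ for all $z'\in B_s(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
For an oriented edge of $F_R$, put $g_{vv'}=\mathsf T(L_v(v'))\,k_{vv'}$. The images of the maps $I_{\Delta,v}$ are abelian. Hence condition (a) implies that $g_{v'v}=g_{vv'}^{-1}$, and that $g_{vv'}g_{v'v''}=g_{vv''}$ for every triangle. Since $F_R$ is simply connected, there are isometries $h_v$ with $h_{v'}=h_vg_{vv'}$. For $\gamma\in G$, the isometry $h_{\gamma v}h_v^{-1}$ is independent of $v$. This defines the action. On the star of $v$ we set $D=h_v\circ\exp_o\circ L_v$. Again by (a), the three definitions on each triangle agree.

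Statements (1) and (2) are scale invariant and hold in any triangle complex. For (2), one takes a vertex as the common point if there is one within a large fixed multiple of $s$ from $z$. Otherwise $B_s(z)$ meets at most one edge, and one takes a point of $B_s(z)$ on this edge, or $z$ itself.

By (2), the points $z,z'$ in (3) lie in the closed star of some vertex $v$. The map $L_v$ is an injective piecewise linear map of a compact polyhedron. So it is bilipschitz, with a constant independent of $R$. As $\exp_o$ does not decrease distances, (3) follows after enlarging $C$.
\end{proof}

From now on, $r$ is a large number and $R=5C^2r$. All constants $c_i,C_i,\delta,\eta$ below are positive and independent of $r$.

Consider the pairs $(z,x)\in F_R\times S$ with $d(Dz,x)<r$. We identify $(z,x)$ with $(z',x)$ if $d(z,z')<2Cr$. By Lemma \ref{lem:dev}(3), this inequality follows already from $d(z,z')<5Cr$. So we have defined an equivalence relation. The class $[z,x]$ consists of the pairs $(z',x)$ with $z'$ in the set
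$$A(z,x)=\{z'\in B_{5Cr}(z)\;;\;d(Dz',x)<r\}\subset B_{2Cr}(z).$$

Let $U$ be the set of classes. It is covered by the charts $x\mapsto[z,x]$, defined on the balls $B_r(Dz)$. Two charts are either disjoint or glued along the whole intersection of their balls. Hence $U$ is a connected Hausdorff manifold, and we equip it with the Riemannian metric for which $[z,x]\mapsto x$ is a local isometry to $S$.

By Lemma \ref{lem:dev}(1), the diagonal action of $G$ on $U$ is free and properly discontinuous. The equivariant map $z\mapsto[z,Dz]$ descends to a map $F\to U/G$. It is injective on fundamental groups, since the covering $U\to U/G$ pulls back to the universal covering of $F$.

\subsection{A smooth neighborhood}
Let $\varphi(s)=\exp\big(-\frac4{1-s^2}\big)$ for $0\leq s<1$, and $\varphi(s)=0$ for $s\geq1$. This is a non-increasing smooth function of $s^2$. As $s\varphi'/\varphi=-8s^2/(1-s^2)^2$, we have
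\begin{equation}\label{eq:phi}
s\varphi'(s)\leq-3\varphi(s)\quad\text{for }s\geq\tfrac12.
\end{equation}
Integrating with respect to area, define
$$\Phi([z,x])=\frac1{r^2}\int_{B_{5Cr}(z)}\varphi\Big(\frac{d(x,Dz')}r\Big)\,dz'.$$
The integrand vanishes outside of $A(z,x)$. Hence $\Phi$ is a well-defined smooth $G$-invariant function on $U$.

Suppose that some $z'\in A(z,x)$ satisfies $d(x,Dz')\leq r/2$. Since $D$ is $1$-Lipschitz, the integrand is then at least $\varphi(3/4)$ on $B_{r/4}(z')$. So $\Phi([z,x])\geq2\eta$, for a constant $\eta$ which we now fix.

Conversely, suppose that $\Phi([z,x])\geq\eta$. By the upper area bound, the representative $(z,x)$ can be chosen with
\begin{equation}\label{eq:deep}
d(x,Dz)\leq(1-\delta)r.
\end{equation}
Therefore, $\{\Phi\geq\eta\}/G$ is compact. Let $W$ be its connected component which contains the image of $F$. Then $G$ embeds into $\pi_1(W)$.

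\begin{lem}\label{lem:grad}
On the level set $\{\Phi=\eta\}$ we have $|\nabla\Phi|\geq c_1/r$. In particular, $W$ is a smooth domain.
\end{lem}

\begin{proof}
Let $\Phi([z,x])=\eta$. Write $A=A(z,x)$ and $s(z')=d(x,Dz')/r$. By the choice of $\eta$, we have $s>1/2$ on $A$.

By Lemma \ref{lem:dev}(2), all triangles meeting $A$ contain a common point $z_*$ with $d(z,z_*)\leq2C^2r$. For $0<\lambda\leq1$, let $z'\mapsto z'_\lambda$ be the homothety with center $z_*$ and ratio $\lambda$ on the union of these triangles. It is injective and multiplies areas by $\lambda^2$. Let $\lambda\mapsto x_\lambda$, $\lambda\in[0,1]$, be the geodesic from $Dz_*$ to $x$. The convexity of the metric of $S$ yields
$$d(x_\lambda,Dz'_\lambda)\leq\lambda\cdot d(x,Dz').$$
Hence, for $\lambda\leq1$ close to $1$,
$$\Phi([z,x_\lambda])\geq\frac{\lambda^2}{r^2}\int_A\varphi(\lambda s(z'))\,dz',$$
with equality at $\lambda=1$. Comparing the derivatives from the left and using \eqref{eq:phi}, we get
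$$\frac d{d\lambda}\Big|_{\lambda=1}\Phi([z,x_\lambda])\leq\frac1{r^2}\int_A\big(2\varphi(s)+s\varphi'(s)\big)\,dz'\leq-\eta.$$
The speed of $x_\lambda$ is at most $(2C^2+1)r$, and the claim follows.
\end{proof}

The next lemma is the only place where the rank of $S$ has to be at most two.

\begin{lem}\label{lem:key}
If $r$ is sufficiently large, then $\partial W$ satisfies \eqref{eq:cond}.
\end{lem}

\begin{proof}
We keep the notation of the last proof. Consider the measure $\mu=r^{-3}|\varphi'(s(z'))|\,dz'$ on $A$. Its total mass is at most $C_1/r$. Let $\xi(z')$ be the gradient of $d_{Dz'}$ at $x$, and let $\nu$ be the outer unit normal of $\{\Phi\geq\eta\}$. Then
$$|\nabla\Phi|\cdot\nu=-\nabla\Phi=\int_A\xi\,d\mu.$$
Let $v$ be a unit vector orthogonal to $\nu$. We differentiate $\Phi$ twice. The term containing $\varphi''$ is bounded by $C_2/r^2$. To the other term we apply \eqref{eq:hess}, and then Jensen's inequality for the convex function $q(\cdot,v)$:
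\begin{align*}
|\nabla\Phi|\cdot\II(v,v)=-\Hess\Phi(v,v)&\geq\kappa^{-1/2}\int_Aq(\xi,v)\,d\mu-\frac{C_2}{r^2}\\
&\geq\kappa^{-1/2}\,\frac{r}{C_1}\,|\nabla\Phi|^2\,q(\nu,v)-\frac{C_2}{r^2}.
\end{align*}
With Lemma \ref{lem:grad} this gives $\II(v,v)\geq c_2\,q(\nu,v)-C_3/r$. So, if $v,w$ is an orthonormal basis of a plane $\sigma$ tangent to $\partial W$, the left hand side of \eqref{eq:cond} is at least
$$\Big(c_2\,q(\nu,v)+c_2\,q(\nu,w)+2\sqrt{q(v,w)}\Big)-\frac{2C_3}r.$$
The bracket vanishes on no orthonormal triple $\nu,v,w$, because there is no abelian subspace of dimension three. By compactness and the homogeneity of $S$, it has a positive lower bound independent of $r$.
\end{proof}

\subsection{Absence of flats}

\begin{proof}[Proof of Theorem \ref{thm:thick}]
Fix $r$ as in Lemma \ref{lem:key}. We claim that no flat of $U/G$ is contained in $W$. Otherwise, lift it to a map $p\mapsto[z(p),x(p)]$ from $\R^2$ to $U$, with representatives satisfying \eqref{eq:deep}. Then $p\mapsto x(p)$ is a flat in $S$, hence an isometric embedding. It follows that
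$$d(z(p),z(p'))\geq|p-p'|-2r.$$
If $|p-p'|<\delta r$, then the image of the segment $pp'$ stays in the chart of $z(p)$, and so $d(z(p),z(p'))<2Cr$. Thus $p\mapsto z(p)$ is a quasi-isometric embedding of $\R^2$ into $F_R$. This contradicts the hyperbolicity of $G$.

In particular, $W$ is not a closed manifold, so $\partial W$ is non-empty. Let $X$ be the asymptotically hyperbolic manifold provided by Theorem \ref{thm:conf}. It is non-positively curved, and $\pi_1(X)=\pi_1(W)$ contains $G$. The curvature is negative outside of $W$, so $X$ has no flats. Now Proposition \ref{prop:close} yields the required closed manifolds.
\end{proof}

\section{A critical complex}\label{sec:complex}

\subsection{The links}
Let $\mathbb H$ denote the quaternions, and let
$$\Gamma=\{\pm1,\pm i,\pm j,\pm k,\tfrac12(\pm1\pm i\pm j\pm k)\}$$
be the binary tetrahedral group. Let $\mathcal T\subset\Gamma$ be the conjugacy class of $\frac12(-1+i+j+k)$. It consists of four elements of order three, which form an orthonormal basis of $\mathbb H$. No two of them commute. There is a homomorphism $\tau:\Gamma\to\Z/3$ with $\tau(\mathcal T)=1$.

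The group $\Gamma$ has seven irreducible complex representations. If $\zeta$ runs through the third roots of unity, these are the three characters $\zeta^\tau$, their three tensor products with the standard representation $\Gamma\subset SU(2)$, and one representation of dimension three. By Schur's lemma, the average of $\mathcal T$ acts in them by the respective scalars
\begin{equation}\label{eq:scalars}
\zeta,\qquad-\zeta/2,\qquad0.
\end{equation}

For a natural number $n$, consider the group
$$P=\{(g_1,\dots,g_n)\in\Gamma^n\;;\;\tau(g_1)=\dots=\tau(g_n)\}.$$
Its elements will be called \emph{points}. The common value of $\tau$ is the \emph{type} of the point. Given distinct $t_1,\dots,t_J\in\mathcal T^n$, we call the cosets $\ell=\{p,pt_\alpha,pt_\alpha^2\}$ \emph{lines}. Each line contains one point of each type, and each point lies on $J$ lines. A pair $(p,\ell)$ with $p\in\ell$ is a \emph{flag}. Let $\Lambda$ be the bipartite graph whose vertices are the points and lines and whose edges are the flags.

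Given positive weights $w_1,\dots,w_J$ with sum $1$, we put $w(\ell)=w_\alpha$ for the lines defined by $t_\alpha$. For a function $f$ on $P$, let $\bar f(\ell)$ be its mean value on $\ell$.

\begin{prop}\label{prop:link}
For large $n$ and $J=n^6$, the elements $t_\alpha$ and the weights $w_\alpha$ can be chosen such that:
\begin{enumerate}
\item Every cycle in $\Lambda$ has at least $10$ edges.
\item Every function $f:P\to\R$ with $\sum_pf(p)=0$ satisfies
$$3\sum_\ell w(\ell)\,\bar f(\ell)^2\leq\frac12\sum_pf(p)^2.$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose $t_1,\dots,t_J\in\mathcal T^n$ independently and uniformly at random. We say that an event is \emph{likely} if its probability tends to $1$ as $n\to\infty$.

\emph{Short cycles.} A coincidence between two of the $t_\alpha$, or a cycle in $\Lambda$ with at most $8$ edges, gives a relation
$$t_{\alpha_1}^{\pm1}\cdots t_{\alpha_m}^{\pm1}=1,\qquad 2\leq m\leq4,$$
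in which cyclically consecutive indices are distinct. We claim that every such word becomes non-trivial for some substitution of elements of $\mathcal T$ for its letters.

This is clear if some letter occurs only once. Otherwise the word is $s^at^bs^ct^d$, with exponents $\pm1$. If $a+b+c+d\neq0$, its image under $\tau$ is not zero. In the remaining cases, the word is a commutator $[s^a,t^b]$ or a square $(s^at^{-a})^2$. For distinct $s,t\in\mathcal T$ the commutator is non-trivial. The square equals $-1$, because $s$ and $t$ are orthogonal. This proves the claim.

Since the coordinates are independent, a given relation holds with probability at most $(1-4^{-4})^n$. There are $O(J^4)$ words. So it is likely that the $t_\alpha$ are distinct and that (1) holds.

\emph{The weights.} Identify the set $\mathcal T$ with $(\Z/2)^2$. Let $\Xi$ be the set of characters $\mathcal T^n\to\{\pm1\}$ which depend on at most two coordinates. It has $O(n^2)$ elements. Consider the matrix
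$$Q_{\chi\psi}=\frac1J\sum_\alpha\chi(t_\alpha)\psi(t_\alpha),\qquad\chi,\psi\in\Xi.$$
Its diagonal entries are $1$. By Hoeffding's inequality, any other entry exceeds $n^{-5/2}$ in absolute value with probability at most $2e^{-n/2}$. So it is likely that $Q$ is $O(n^{-1/2})$-close to the identity as an operator on $\ell^1(\Xi)$.

Let $e$ be the basis vector of the trivial character. Put $c=Q^{-1}e$ and
$$w_\alpha=\frac1J\sum_{\chi\in\Xi}c_\chi\,\chi(t_\alpha)=\frac{1+O(n^{-1/2})}J.$$
These numbers are positive. The equation $Qc=e$ says that they sum to $1$, and that the measure $\sum w_\alpha\delta_{t_\alpha}$ projects to the uniform measure on any two coordinates.

\emph{The spectral gap.} For a unitary representation $\pi$ of $P$, put
$$B_\pi=\sum_\alpha w_\alpha\pi(t_\alpha),\qquad\Pi_\pi=\tfrac13(1+B_\pi+B_\pi^*).$$
The left hand side in (2) is $\langle\Pi_\pi f,f\rangle$ for the right regular representation. Every irreducible representation of $P$ is contained in the restriction of an irreducible representation $\pi=\pi_1\otimes\dots\otimes\pi_n$ of $\Gamma^n$. Hence it suffices to show $\Pi_\pi\leq\frac12$ for all such $\pi$ which are not trivial on $P$.

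The average of $\pi$ over $\mathcal T^n$ is a scalar $\theta$, namely a product of $n$ numbers from \eqref{eq:scalars}. Let $m$ be the number of factors $\pi_i$ of dimension larger than $1$. The other factors are constant on $\mathcal T$. So, by the choice of the weights, $B_\pi=\theta$ whenever $m\leq2$.

If $m=0$, then $\theta^3=1$, and $\pi$ restricts to the character $\theta^\tau$ of $P$. Thus $\theta\neq1$ and $\Pi_\pi=0$. If $m=1$, then $\operatorname{Re}\theta\in\{-\frac12,0,\frac14\}$. If $m=2$, then $|\theta|\leq\frac14$. In both cases $\Pi_\pi\leq\frac12$.

If $m\geq3$, then $|\theta|\leq\frac18$. The matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp} implies that the mean of $J$ independent random unitary $d\times d$ matrices differs from its expectation by more than $\epsilon$, in operator norm, with probability at most $2d\,e^{-J\epsilon^2/32}$. There are $7^n$ representations $\pi$, of dimension at most $3^n$. So it is likely that $\|\frac1J\sum\pi(t_\alpha)-\theta\|\leq\frac1{16}$ for all of them. Then $\|B_\pi\|\leq\frac3{16}+O(n^{-1/2})\leq\frac14$, and again $\Pi_\pi\leq\frac12$.
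\end{proof}

\subsection{The complex}\label{subsec:F}
We fix data as in Proposition \ref{prop:link}, with $J\geq4$. For each ordered pair of flags $(p_1,\ell_1),(p_2,\ell_2)$ such that $p_1$ and $p_2$ have the same type, take a triangle $\Delta$ with the vertices
$$v_0=(p_1,p_2),\qquad v_1=(*,\ell_2),\qquad v_2=(\ell_1,*).$$
Here $*$ is a formal symbol. These triangles form a finite connected simplicial complex $F$. We make it a triangle complex by identifying $\Delta$ with the triangle
$$v_1=(0,0),\qquad v_0=(1,0),\qquad v_2=(1,1)$$
in $\R^2$.

The triangles containing $(*,\ell_2)$ correspond to the flags $(p_1,\ell_1)$, since $p_2\in\ell_2$ is determined by its type. Thus the link of $v_1$ is $\Lambda$, and so is the link of $v_2$. The link of $v_0$ is the complete bipartite graph on the lines through $p_1$ and the lines through $p_2$.

\begin{lem}\label{lem:hyp}
The group $\pi_1(F)$ is hyperbolic, and none of its finite index subgroups is free. In particular, it is non-elementary.
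\end{lem}

\begin{proof}
Replace each triangle by the hyperbolic triangle with the angles $\frac\pi2,\frac\pi5,\frac\pi5$ at $v_0,v_1,v_2$. By Proposition \ref{prop:link}(1), all cycles in the links have length at least $2\pi$. So this metric is locally CAT($-1$), \cite[II.5.2, II.5.6]{BH}. Hence $F$ is aspherical and $\pi_1(F)$ is hyperbolic.

Let $L$ be the number of lines. Then $F$ has $3L^2$ triangles and $L^2+6L^2/J$ edges, so its Euler characteristic exceeds $1$. Therefore, every connected finite cover of $F$ has positive second Betti number, and its fundamental group is not free.
\end{proof}

\subsection{The symmetric space}
Let $V_1,V_2$ be two copies of the real Euclidean space $\mathbb H^n$, and let $V=V_1\oplus V_2$. Let $S$ be the symmetric space of $O(2,8n)$. It has rank two. We identify $T_oS$ isometrically with $\R^2\otimes V$, and $O(V)\subset K$ acts on the second factor. For orthonormal pairs $a,a^\perp\in\R^2$ and $e,f\in V$, the vectors $a\otimes e$ and $a^\perp\otimes f$ span an abelian plane.

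\begin{lem}\label{lem:model}
The complex $F$ is modelled on $S$.
\end{lem}

\begin{proof}
Write $t_\alpha=\cos\frac{2\pi}3+\sin\frac{2\pi}3\cdot\iota_\alpha$, where all coordinates of $\iota_\alpha\in\mathbb H^n$ are imaginary unit quaternions. To a flag $(p,\ell)$, with $\ell$ defined by $t_\alpha$, we assign the orthonormal pair
$$b=p/\sqrt n,\qquad y=b\,\iota_\alpha$$
in $\mathbb H^n$. It determines the flag. We also assign to the flag the basis $a,a^\perp$ of $\R^2$ obtained by rotating the standard basis through $\frac{2\pi}3\tau(p)$.

Replacing $p$ by $pt_\alpha$ rotates each of the frames $(b,y)$ and $(a,a^\perp)$ through $\frac{2\pi}3$ in its own plane. Hence
\begin{equation}\label{eq:line}
a\otimes b+a^\perp\otimes y
\end{equation}
depends only on $\ell$. It also determines $\ell$: as a linear map $\R^2\to\mathbb H^n$, it sends the three possible vectors $a$ to the three normalized points of $\ell$. Similarly, $a\otimes b$ determines $p$, since the three possible vectors $a$ are pairwise linearly independent.

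Let $\Delta$ be the triangle given by $(p_1,\ell_1),(p_2,\ell_2)$. We regard the frame $(b_i,y_i)$ of the $i$-th flag as lying in $V_i$. Both flags have the same basis $a,a^\perp$. Define
$$I_{\Delta,v}(s,t)=s\cdot a\otimes e+t\cdot a^\perp\otimes f,\qquad
(e,f)=\begin{cases}(b_1,y_1)&\text{for }v=v_1,\\(y_2,y_1)&\text{for }v=v_0,\\(y_2,-b_2)&\text{for }v=v_2.\end{cases}$$

Let $k_{v_1v_0}\in O(V)$ be the reflection exchanging $b_1$ and $y_2$. Let $k_{v_0v_2}$ be the reflection exchanging $y_1$ and $-b_2$. Each of them depends only on the endpoints of its edge. They commute, as $b_1,y_1,b_2,y_2$ are orthonormal. Let $k_{v_1v_2}$ be their product. It exchanges the frames $(b_1,y_1)$ and $(y_2,-b_2)$ and fixes their orthogonal complement. When we pass to another triangle containing the edge $v_1v_2$, these two frames are rotated through the same angle. So $k_{v_1v_2}$ also depends only on its edge. Condition (a) of Definition \ref{defn:model} now holds by construction.

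We turn to (b). The points of $\Delta$ are $v_1+(s,t)$ with $0\leq t\leq s\leq1$, and $L_{v_1}$ has to send such a point to
$$s\cdot a\otimes b_1+t\cdot a^\perp\otimes y_1.$$
For $t=0$ this depends only on $s$ and $p_1$, and for $t=s$ only on $s$ and $\ell_1$. So $L_{v_1}$ is well defined. The displayed tensor determines its singular values $s$ and $t$. If $s>t$, it determines $a\otimes b_1$ and hence $p_1$. If $t>0$, it determines the isometric factor \eqref{eq:line} of its polar decomposition and hence $\ell_1$. Thus $L_{v_1}$ is injective.

The map $L_{v_2}$ sends $v_2-(t,s)$, where $0\leq t\leq s\leq 1$, to $s\cdot a^\perp\otimes b_2-t\cdot a\otimes y_2$. The rotation of $\R^2$ through $-\frac\pi2$ turns this into $s\cdot a\otimes b_2+t\cdot a^\perp\otimes y_2$, and the same argument applies.

Finally, $L_{v_0}$ sends $v_0+(-s,t)$, where $s,t\geq0$, to $-s\cdot a\otimes y_2+t\cdot a^\perp\otimes y_1$. Here $a,p_1,p_2$ are fixed. So this tensor determines $s$ and $t$, the line $\ell_2$ if $s>0$, and the line $\ell_1$ if $t>0$. Conversely, it depends only on these data. Hence $L_{v_0}$ is well defined and injective.
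\end{proof}

\section{Main result}\label{sec:main}

\subsection{Flat triangles}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Let $F$ be the complex from Subsection \ref{subsec:F}. In view of Lemmas \ref{lem:hyp} and \ref{lem:model}, it remains to find the flat triangle. Let $F'=\tilde F/G'$ be the finite cover corresponding to $G'$. A triangle lying over $(p_1,\ell_1),(p_2,\ell_2)$ gets the weight $w(\Delta)=w(\ell_1)w(\ell_2)$.

Let $\phi$ be a $G'$-equivariant map from the vertices of $\tilde F$ to $\tilde N$. For a triangle $\Delta=v_0v_1v_2$, put
$$a_1=d(\phi v_0,\phi v_1),\qquad a_2=d(\phi v_0,\phi v_2),\qquad c=d(\phi v_1,\phi v_2).$$
Define the energy of $\phi$ as
$$E(\phi)=\sum_{\Delta\subset F'}w(\Delta)\,(a_1^2+a_2^2).$$

We first find a minimizer. Along a minimizing sequence, the lengths of all edges stay bounded. Hence every element of $G'$ has bounded displacement at the images of a fixed vertex. If these images subconverge in $\tilde N$, we obtain a minimizer. Otherwise they subconverge to a point at infinity which is fixed by $G'$. If $N$ is closed, we move these images into a compact set by deck transformations. This conjugates the embedding of $G'$, and by the displacement bound only finitely many conjugate embeddings occur. So a minimizer $\phi$ exists in this case as well.

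For a triangle $\Delta$ and $i=0,1,2$, let $\beta_i$ be the inner product of the two vectors $\log_{\phi v_i}\phi v_j$, $j\neq i$. Adding three instances of \eqref{eq:cos}, we get
\begin{equation}\label{eq:lower}
\beta_0+\beta_1+\beta_2\geq\tfrac12(a_1^2+a_2^2+c^2).
\end{equation}
We are going to prove the opposite inequality on average.

Let $v$ be a vertex lying over $(p_1,p_2)$. Denote by $u_{\ell_1}$ and $u'_{\ell_2}$ the images under $\log_{\phi v}\circ\,\phi$ of its neighbors over $(\ell_1,*)$ and $(*,\ell_2)$. The weights of the lines through a point sum to $1$. So the first variation of $E$ at $v$ gives
$$\sum_{\ell_1\ni p_1}w(\ell_1)u_{\ell_1}+\sum_{\ell_2\ni p_2}w(\ell_2)u'_{\ell_2}=0.$$
Consequently,
\begin{equation}\label{eq:v0}
\sum_{\Delta\ni v}w(\Delta)\,\beta_0=\Big\langle\sum w(\ell_1)u_{\ell_1},\sum w(\ell_2)u'_{\ell_2}\Big\rangle\leq0.
\end{equation}

Now let $v$ lie over $(*,\ell_2)$. Its neighbors are indexed by the points $p$ and the lines $\ell$. Denote their images under $\log_{\phi v}\circ\,\phi$ by $u_p$ and $u_\ell$. All terms $|u_p|^2$ enter $E$ with the same coefficient $w(\ell_2)$, and the terms $|u_\ell|^2$ do not enter. So the first variation gives $\sum_pu_p=0$. Let $\bar u_\ell$ be the mean of the $u_p$ with $p\in\ell$. Applying Proposition \ref{prop:link}(2) to each coordinate, we obtain
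\begin{align*}
\sum_{(p,\ell)}w(\ell)\Big(\langle u_p,u_\ell\rangle-\tfrac14|u_\ell|^2\Big)
&=3\sum_\ell w(\ell)\Big(\langle\bar u_\ell,u_\ell\rangle-\tfrac14|u_\ell|^2\Big)\\
&\leq3\sum_\ell w(\ell)\,|\bar u_\ell|^2\leq\frac12\sum_{(p,\ell)}w(\ell)\,|u_p|^2,
\end{align*}
where $(p,\ell)$ runs through the flags. The vertices over $(\ell_1,*)$ are treated in the same way. Thus, for $i=1,2$ and every vertex $v$ of the form $v_i$,
\begin{equation}\label{eq:vi}
\sum_{\Delta\ni v}w(\Delta)\,\beta_i\leq\sum_{\Delta\ni v}w(\Delta)\,\big(\tfrac12a_i^2+\tfrac14c^2\big).
\end{equation}

We sum \eqref{eq:v0} and \eqref{eq:vi} over the vertices of $F'$:
$$\sum_{\Delta\subset F'}w(\Delta)(\beta_0+\beta_1+\beta_2)\leq\sum_{\Delta\subset F'}w(\Delta)\cdot\tfrac12(a_1^2+a_2^2+c^2).$$
All weights are positive, so \eqref{eq:lower} is an equality for every $\Delta$. Hence the $\phi$-images of the vertices of any triangle either span a flat triangle or lie on a geodesic.

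Assume that the second alternative always holds. Extend $\phi$ geodesically to the edges. The boundary of each triangle is then mapped onto a geodesic segment, possibly a point, and we extend $\phi$ equivariantly over the triangles with values in these segments. The resulting map $F'\to N$ induces the embedding of $G'$, up to conjugation. Its image is a finite union of compact geodesic segments, hence a finite graph. So $G'$ embeds into a free group, in contradiction to Lemma \ref{lem:hyp}.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:thick} to the complex $F$ from Theorem \ref{thm:complex}. In every dimension $\geq\dim S+3$ we obtain a closed non-positively curved manifold $M$ whose fundamental group is hyperbolic and contains $\pi_1(F)$.

If a finite index subgroup of $\pi_1(M)$ embeds into $\pi_1(N)$, then so does a finite index subgroup $G'$ of $\pi_1(F)$. Hence (1) follows from Theorem \ref{thm:complex}. In particular, $M$ has no metric of negative curvature.

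Assume that the curvature of $N$ is pinched between two negative constants. Then every discrete group of isometries of $\tilde N$ with a fixed point at infinity is virtually nilpotent, \cite{Bow93}, \cite{Bow95}. The group $G'$ is non-elementary hyperbolic, so it has no such fixed point. By Theorem \ref{thm:complex}, $\tilde N$ contains a flat triangle. This contradiction proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
Let $N$ be a finite cover of $M$ with an analytic metric of non-positive curvature. By Theorem \ref{thm:main}, there is a flat triangle in $\tilde N$. Let $\sigma$ be its tangent plane at an interior point $x$. The function
$$(v,w)\mapsto d^2(\exp_xv,\exp_xw)-|v-w|^2$$
is analytic on $\sigma\times\sigma$ and vanishes near the origin. So it vanishes identically, and $\exp_x|_\sigma$ is a flat. This is impossible, since $\pi_1(N)$ is hyperbolic.
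\end{proof}

\end{document}
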